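\documentclass[oneside,10pt]{amsart}
\usepackage{geometry,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\dv}{\operatorname{div}}

\title{Local uniformization in mixed characteristic when the residue characteristic is large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $X$ be an integral scheme of finite type over a field or over a discrete valuation ring, and let $\nu$ be a valuation of its function field having a center on $X$. The Local Uniformization problem asks for a birational model, dominating $X$, on which the center of $\nu$ is a regular point. O. Zariski solved it over fields of characteristic zero \cite{Za}.

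In mixed characteristic $(0,p)$ the problem was solved in dimension two by S. Abhyankar \cite{Ab}, and in dimension three by V. Cossart and O. Piltant \cite{CP2}. In higher dimension, H. Knaf and F.-V. Kuhlmann treated Abhyankar valuations, under some additional hypotheses \cite{KK}. An arbitrary valuation can be uniformized after a finite extension of the function field \cite{dJ}, whose degree can be taken to be a power of $p$ \cite{Te}. To our knowledge, in dimension four or more there was no prime $p$ for which the problem had been solved in mixed characteristic.

Local Uniformization is one of the main motivations for the theory of key polynomials, as J. Decaup, W. Mahboub and M. Spivakovsky explain in \cite{DMS}. The work of J.-C. San Saturnino \cite{SS} and of S. D. Cutkosky and H. Mourtada \cite{CM} locates the difficulty in the limit key polynomials, or in the defect, of a projection. One would therefore like to use a generic projection of local degree less than $p$. Mixed characteristic brings a second difficulty. Every fibration of $X$ has the function $p$ in its base, so no fibration is generic.

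We overcome both difficulties when $p$ is large compared with the dimension. The main results are the following.

Theorem \ref{main}: Let $V$ be a complete discrete valuation ring of characteristic zero, with algebraically closed residue field of characteristic $p$. Let $X$ be an integral flat $V$-scheme of finite type whose generic fiber has dimension $n-1$. If
\[
p>6\cdot4^{n}\,n!,
\]
then every valuation centered on $X$ admits Local Uniformization.

Theorem \ref{effective}: In characteristic $p>6\cdot 4^n n!$ and dimension $n$, a function $g$ can be made monomial along a rank one valuation $v$ by a modification whose Jacobian has value at most $C\,v(g)$. The constant $C$ depends only on $n$.

In Theorem \ref{main} the bound on $p$ does not depend on the equations of $X$, the valuation is arbitrary, and no extension of $V$ or of the function field is made. We do not obtain a global resolution, and we say nothing about small primes.

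The linear bound in Theorem \ref{effective} is what connects the two characteristics. If $v(g)$ is much smaller than $v(p)$, the modification cannot distinguish $p$ from $0$, and so it lifts to mixed characteristic. A function of large value is treated by finitely many such small steps.

Several earlier ideas are used. Our bound on multiplicities comes from Lech's inequality \cite{Le}, in the spirit of Mumford's bound for the singularities of semistable varieties \cite{Mu}. The passage to a tame cover is Jung's method, as in \cite{BP}, and Lemma \ref{zariski} is a form of Zariski's reduction of multiplicity. Comparing the two characteristics modulo $p$ goes back to Krasner and Deligne \cite{De}. The approximation at the end of Proposition \ref{transfer} is close to the descent arguments of \cite{CP1}. Coarsenings of ultrapowers, as in Lemma \ref{ultra}, are used by F. Jahnke and K. Kartas \cite{JK}.

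In \S\ref{prelim} we introduce a quantitative notion of birationality. In \S\ref{charp} we prove Theorem \ref{effective}, and in \S\ref{mixed} we deduce Theorem \ref{main}.

\section{Preliminaries and notation}\label{prelim}

Throughout the paper, $k$ is an algebraically closed field of characteristic $p$ and $W$ is its ring of Witt vectors. We put $e(n)=6\cdot4^n n!$ and assume that $p>e(n)$. The letter $C$ denotes a constant depending only on $n$, which may change from line to line.

\begin{itemize}
\item In \S\ref{prelim} and \S\ref{charp} we fix a complete rank one valuation ring $\cO\supset k$, with valuation $v$ and algebraically closed field of fractions $\cK$. A \textbf{point} of a local $k$-algebra $R$ is a local $k$-homomorphism $\sigma\colon R\to\cO$, not necessarily injective. We write $v(a)$ for $v(\sigma(a))\in[0,\infty]$. Homomorphisms of pointed rings are required to respect the points.

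\item A \textbf{germ} of dimension $n$ is the henselization $S$ of a local ring of a smooth $n$-dimensional $k$-variety, together with a point. The local ring need not be that of a closed point. \textbf{Coordinates} on $S$ are $n$ elements whose differentials form a basis of $\Omega_{S/k}$. The Jacobian of a homomorphism of germs is computed in coordinates. A \textbf{monomial} is a unit times a product of powers of members of a regular system of parameters. The parameters which occur are its \textbf{variables}. We write $S\{Z\}$ for the henselization of $S[Z]$ at $(\m_S,Z)$.

\item \textbf{Newton's lemma.} Consider $c$ equations $F_1,\dots,F_c$ on a smooth scheme, with \'etale coordinates, over a henselian local domain. Let $x$ be a section and let $\delta\ne0$ be the value at $x$ of a $c\times c$ minor of the Jacobian matrix. If $F(x)\in\delta^2\mathfrak a$ with $\mathfrak a\subset\m$, there is a solution congruent to $x$ modulo $\delta\mathfrak a$. Two solutions which are congruent to $x$ modulo $\delta\m$, and have the same coordinates outside the minor, are equal.

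\item \textbf{The Jacobian theorem} \cite{LS}. Let $A$ be a regular domain and $B\supset A$ a finitely generated domain, with $\Frac B$ finite and separable over $\Frac A$. Then the zeroth Fitting ideal of $\Omega_{B/A}$ multiplies the normalization of $B$ into $B$.
\end{itemize}

The next definition measures how much precision is lost when the functions on a modification are computed from the original ones by ring operations and divisions.

\begin{defn}
Let $S$ be a germ. A \textbf{test} consists of a local domain $Q$, of any characteristic, a subfield $K_0\subset\Frac Q$, a non-zero element $d\in\m_Q$, and a ring homomorphism $\beta\colon S\to Q/(d)$.

Let $d'$ divide $d$. An element $a\in S$ is \textbf{rational modulo} $d'$ if the image of $\beta(a)$ in $Q/(d')$ has a representative in $Q\cap K_0$. A ring mapping to $S$ is called rational if its image is. For $c\in S$ we also write $c$ for a lift of $\beta(c)$ to $Q$. If $d\in c\,\m_Q$, the ideal $(d/c)$ does not depend on the lift.

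Let $b\in S$. A homomorphism $R\to S$ has \textbf{loss} $b$ if the following holds for every test such that $\beta(\m_S)$ is nilpotent and $d\in b\,\m_Q$: if $R$ is rational modulo $d$, then $S$ is rational modulo $d/b$.
\end{defn}

Losses multiply under composition.

\begin{lem}\label{rules}
Fix a test.
\begin{enumerate}
\item If $a=cy$ in $S$, where $a,c$ are rational modulo $d$ and $d\in c\,\m_Q$, then $y$ is rational modulo $d/c$.
\item Let $u$ be a monomial with $d\in u\,\m_Q$, and let $c_1,\dots,c_l$ be divisors of $u$ which are rational modulo $d$. Then every element $\prod c_i^{a_i}$ of $S$, with $a_i\in\mathbb Z$, is rational modulo $d/u$.
\item Suppose that $\beta(\m_S)$ is nilpotent. Let $R'\to S$ be local, where $R'$ is the henselization of a localization of a ring which is rational modulo $d$. Then $R'$ is rational modulo $d$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the representatives of $a$ and $c$ in $Q\cap K_0$ lie in $c(y+(d/c))$ and $c(1+(d/c))$. Their quotient represents $y$.

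In (2), lift the variables of $u$ and the units involved. This gives lifts of the $c_i$ whose product, with exponents $a_i$, lifts the given element. The rational representatives of the $c_i$ differ from these lifts by factors in $1+(d/u)$.

For (3), the inverse of a rational unit is rational, and the localization maps onto $R'/\m_{R'}^N$ for every $N$.
\end{proof}

\begin{lem}\label{toric}
Let $T$ be a germ and $u=u_1\cdots u_r$ a product of distinct members of a regular system of parameters, with $v(u)<\infty$. Let $R'\supset T$ be a pointed normal local domain, finite of degree less than $p$ over $T$ and \'etale over $T[1/u]$. Let $\Phi$ be a finite set of units of $R'[1/u]$. There are a germ $S$ and a homomorphism $R'\to S$ with the following properties.
\begin{enumerate}
\item The element $u$ is a monomial in $S$. If $\varphi,\varphi'\in\Phi$ and $v(\varphi)\ge v(\varphi')$, then $\varphi/\varphi'\in S$.
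\item The ring $S$ is the henselization of a localization of a ring generated over $R'$ by Laurent monomials in divisors of $u$. In particular $R'\to S$ has loss $u$.
\item The Jacobian of $T\to S$ divides $u$. A derivation of $T$ preserving each $(u_i)$ extends to $S$ and preserves the ideal of each variable of $u$ in $S$.
\end{enumerate}
\end{lem}

\begin{proof}
The cover is tame, since its degree is less than $p$. By Abhyankar's lemma \cite{GM}, $R'$ with the divisor of $u$ is log regular and Kummer log \'etale over $T$. Its monoid is generated by divisors of $u$. Blow up the fractional monomial ideals $(\varphi,\varphi')$, resolve by a subdivision of the fan \cite[\S10]{Ka}, and henselize at the center of the point. This gives (1) and, with Lemma \ref{rules}, (2). Part (3) holds because $S$ is log \'etale over $T$.
\end{proof}

\section{Uniformization with a linear bound in characteristic $p$}\label{charp}

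\subsection{The statement}

\begin{defn}
Let $S$ be a germ of dimension $n$. A \textbf{presentation} over $S$ is a ring
\[
R=S\{Z_1,\dots,Z_c\}/(F_1,\dots,F_c),\qquad F_i\in S[Z],\quad F_i\equiv Z_i^{n_i}\bmod\m_S,
\]
together with a point extending that of $S$ and a $c\times c$ minor $\delta$ of the Jacobian matrix of $F$. The matrix is taken with respect to coordinates of $S$ and the $Z_i$. We denote by $y_1,\dots,y_n$ the coordinates not involved in $\delta$. We allow $c=0$, in which case $R=S$ and $\delta=1$.
\end{defn}

The ring $R$ is free over $S$, with basis the monomials $Z^\alpha$ such that $\alpha_i<n_i$ for all $i$.

\begin{thm}\label{effective}
Let $R$ be a presentation over $S$. Let $g\in S$ be divisible by $\delta$ in $R$, and let $\Lambda>0$ be a real number with $v(g)\le\Lambda$. Assume that, for $a_\alpha\in S$,
\begin{equation}\label{orth}
v\Big(\sum a_\alpha Z^\alpha\Big)>2\Lambda\quad\Longrightarrow\quad v(a_\alpha)>\Lambda\ \text{ for all }\alpha .
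\end{equation}
Then there are a germ $S'$ of dimension $n$, with coordinates $s'$, and a homomorphism $R\to S'$ with some loss $b$, such that $gb$ is a monomial in $S'$ and
\[
v(b)\le C\Lambda,\qquad v\big(\det(\partial y/\partial s')\big)\le C\Lambda .
\]
\end{thm}

Condition \eqref{orth} is automatic when $c=0$. If $g$ is a unit we may take $S'=R$, so from now on $g$ is not a unit.

\subsection{A projection of small degree}

\begin{lem}\label{lech}
Let $r$ be the Krull dimension of $S$. For $t>0$ put $I_t=\{a\in S: v(a)>t\}$, and let $\ell(t)$ be the length of $S/I_t$. If $v(g)\le t$, then
\[
\ell(2t)\le2^r\ell(t),\qquad e(I_t;S)\le r!\,\ell(t),\qquad e(I_t;S/(g))\le(r-1)!\,\ell(2t).
\]
\end{lem}

\begin{proof}
The ideal $I=I_t$ is $\m_S$-primary, and $I^2\subset I_{2t}$. Take initial ideals in the completion of $S$. That of $I^2$ contains the squares of the monomials in that of $I$, and these squares generate an ideal of colength $2^r\ell(t)$. This proves the first inequality. The second is Lech's inequality \cite{Le}.

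For the third, put $I'=I_{t+v(g)}$, so that $(I':g)=I$. Let $q$ be a power of $p$. Since Frobenius is flat, $(I'^{[q]}:g^i)\subset(I'^{[q]}:g^q)=I^{[q]}$ for $i\le q$. Hence each of the first $q$ graded pieces of the $g$-adic filtration of $S/I'^{[q]}$ maps onto $S/(I^{[q]}+(g))$. Therefore
\[
q\cdot\operatorname{length}S/(I^q+(g))\le\operatorname{length}S/I'^{[q]}\le q^r\ell(2t).
\]
Let $q$ tend to infinity.
\end{proof}

Write $R$ as the henselization at a point $\eta$ of an affine scheme $X_0$, defined by the $F_i$ in a smooth scheme on which our coordinates are \'etale. After shrinking $X_0$, we may assume that $\delta$ divides $g$ on $X_0$ and that its ring of functions is generated by units $s_1,\dots,s_l$. The point of $R$ gives a smooth point $P\in X_0(\cK)$.

Embed $X_0$ in an affine space whose coordinates include the $y_i$. Let $X$ be the projective closure of the component containing $P$, and let $H$ be the hyperplane at infinity. The open set $X^\circ=(X\setminus H)\setminus\{g=0\}$ is smooth, and $\omega=dy_1\wedge\dots\wedge dy_n/\delta$ generates $\Omega^n$ on it. For regular functions $f_0,\dots,f_n$ on $X\setminus H$, the \textbf{Wronskian}
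\[
J(f_0,\dots,f_n)=f_0^{n+1}\,d(f_1/f_0)\wedge\dots\wedge d(f_n/f_0)
\]
is multilinear and alternating. It is the product of $\omega$ and a regular function.

\begin{prop}\label{projection}
There are regular functions $f_0,\dots,f_n$ on $X\setminus H$ and a normal model $Y$ of $X$ containing $P$, with the following properties. Put $x_i=f_i/f_0$ and $J(f_0,\dots,f_n)=\theta\omega$. Let $R_1$ be the henselized local ring of $Y$ at the center of $P$.
\begin{enumerate}
\item The $x_i$ lie in $R_1$, and $R_1$ is finite over the corresponding henselized local ring $A_0$ of $k[x]$. It has degree at most $e(n)$ over a germ $A\subset R_1$ which is \'etale over $A_0$.
\item There is $\Delta\in A$, of order at most $e(n)$, such that $R_1[1/\Delta]$ is \'etale over $A$, and $g,f_0,\theta,s_1,\dots,s_l$ are units of $R_1[1/\Delta]$.
\item The values $v(f_0)$, $v(\theta)$ and $v(\Delta)$ are at most $C\Lambda$.
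\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: two linear systems.} Let $\cI$ be the $\eta$-primary ideal sheaf on $X$ with stalk $\{v>2\Lambda\}$, and let $\lambda$ be its colength at $\eta$. If $\rho$ is the rank of $R$ over $S$, then \eqref{orth} gives $\lambda\ge\rho\,\ell(\Lambda)$. The stalk of $\cI$ contains $I_{2\Lambda}$ after henselization. By Lemma \ref{lech}, the multiplicities at $\eta$ satisfy
\begin{equation}\label{mult}
e(\cI;X)\le 2^r r!\,\lambda,\qquad e(\cI;\dv g)\le4^r(r-1)!\,\lambda .
\end{equation}

Let $m$ be large. Put $U_0=H^0(X,mH)$ and $U_*=H^0(X,\cI(mH))$, viewed as spaces of functions. The codimension of $U_*$ in $U_0$ is
\[
N=(1+o(1))\,\lambda\deg(\overline\eta)\,m^{n-r}/(n-r)! .
\]
The sheaf $\cI((m-1)H)$ is globally generated, and some power of $g$ has value in $(2\Lambda,3\Lambda]$. So this sheaf has a section $w$ with $v(w)\le3\Lambda$. The space $U_*$ contains $w$ and its products with the affine coordinates. Thus it embeds the complement of $H\cup\{w=0\}$.

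Let $Z\subset X$ be a fixed subvariety of dimension $i$. If $\eta\in Z$, passing from $U_0$ to $U_*$ lowers its degree by at most
\[
\binom{i}{n-r}e(\cI;Z)\deg(\overline\eta)\,m^{n-r}+o(m^{n-r}).
\]
If $\eta\notin Z$, the decrease is $o(m^{n-r})$. By \eqref{mult}, the decrease is therefore at most
\begin{equation}\label{drops}
(2^nn!+o(1))N\ \text{ for }X,\qquad(4^n(n-1)!+o(1))N\ \text{ for }Z,
\end{equation}
where $Z$ is now any fixed effective $(n-1)$-cycle with $Z\le\dv g$ near $\eta$.

\emph{Step 2: a potential.} Choose a valuation ring $\cO^+$ of $\cK$ with $k\subset\cO^+\subset\cO$ and residue field $k$, and let $v^+$ be its valuation. The values $v^+(f(P))$ filter $U_0$ by a chain of $N$ steps, each of codimension one, which ends at $U_*$.

For $U$ in this chain, let $J(U)$ be the span of the Wronskians of elements of $U$. Fix a normal projective model dominating $X$ on which the moving parts $L_U$ and $J_U$ of all the systems $U$ and $J(U)$ are base point free. Let $\mathcal D(U)$ be the finite set of prime divisors $E$ on this model such that either the center of $E$ on $X$ is not in $X^\circ$, or $U$ vanishes along $E$ to higher order than $U_0$, or $J(U)$ vanishes along $E$ to higher order than $J(U_0)$. Put
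\[
\Theta(U)=2L_U^n+L_U^{n-1}J_U+\sum_{E\in\mathcal D(U)}L_U^{n-1}E .
\]
We claim that
\begin{equation}\label{total}
\Theta(U_0)-\Theta(U_*)\le(5\cdot4^nn!+o(1))N .
\end{equation}

Write $L_0=mH$ and $L_*=L_0-G$ for the two moving parts, where $G$ is the divisor of $\cI$, and put $a=L_0^n-L_*^n$. The identity $J(w'f_0,\dots,w'f_n)=w'^{n+1}J(f_0,\dots,f_n)$, applied to sections $w'$ of $\cI((m-1)H)$, shows that $J_{U_*}-J_{U_0}+(n+1)G$ is effective.

Next, $J_{U_0}\sim(n+1)(m-1)H+Z$, where $Z$ is the member defined by $dy_1\wedge\dots\wedge dy_n$ of the moving part of the Wronskians of linear forms. Near $\eta$, the image of $Z$ on $X$ is at most $\dv\delta\le\dv g$. Both $L_*^{n-1}G$ and $(L_0^{n-1}-L_*^{n-1})L_0$ are at most $a$. Hence
\[
L_0^{n-1}J_{U_0}-L_*^{n-1}J_{U_*}\le2(n+1)a+(L_0^{n-1}-L_*^{n-1})Z .
\]
Divisors contracted on $X$ contribute non-positively to the last term.

Finally, $\mathcal D(U_0)\subset\mathcal D(U_*)$, and the sum of the members of $\mathcal D(U_0)$ has image at most $\dv g$ near $\eta$. By \eqref{drops}, the left side of \eqref{total} is at most $\big((2n+4)2^nn!+2\cdot4^n(n-1)!+o(1)\big)N$. This proves the claim.

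For large $m$, some step $U\supset U'$ of the chain therefore satisfies
\begin{equation}\label{step}
\Theta(U)-\Theta(U')\le5\cdot4^nn! .
\end{equation}

\emph{Step 3: bounded multiplicities.} Let $Y$ be the normalization of the image of $X$ under $U$. It is isomorphic to $X$ near $P$. Let $\xi\in Y$ be the center of $P$ with respect to $v^+$. This is a closed point, and $U'$ consists of the sections vanishing at $\xi$.

Choose general elements $f_0\in U$ and $f_1,\dots,f_n\in U'$. Their Wronskian is also the Wronskian of $n+1$ general elements of $U$. Since $U\ne U_*$, we have $v(f_0)\le2\Lambda$. Since $J(w,wy_1,\dots,wy_n)=w^{n+1}\delta\omega$, multilinearity gives $v(\theta)\le(3n+4)\Lambda$.

Let $\n$ be the $\m_\xi$-primary ideal generated by $U'/f_0$. Let $D$ be the image on $Y$ of the sum of the members of $\mathcal D(U)$. Let $D'$ be the image of the member of $J_U$ defined by $\theta\omega$. This member contains no divisor contracted on $Y$. Put
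\[
\Gamma=D+D',\qquad e_0=e(\n;Y),\qquad\mu=e(\n;\Gamma).
\]
Write $L,J,L',J'$ for $L_U,J_U,L_{U'},J_{U'}$. The base locus of $U'$ on $Y$ is finite. So passing from $L$ to $L'$ lowers the degree of each positive-dimensional subvariety $Z\subset Y$ by at least $e(\n;Z)$. For $n\ge2$ we obtain
\begin{align*}
L^n-L'^n&\ge e_0,\\
L^{n-1}J-L'^{n-1}J'&\ge e(\n;D')+L'^{n-1}(J-J'),\\
\sum_{\mathcal D(U)}L^{n-1}E-\sum_{\mathcal D(U')}L'^{n-1}E&\ge e(\n;D)-L'^{n-1}(L-L')-L'^{n-1}(J-J').
\end{align*}
In the last line we used that every member of $\mathcal D(U')\setminus\mathcal D(U)$ occurs in one of the effective divisors $L-L'$ and $J-J'$. Moreover $L'^{n-1}(L-L')\le L^n-L'^n$. Thus $e_0+\mu\le\Theta(U)-\Theta(U')$. For $n=1$ the same computation bounds $e_0$, while $\mu\le1$. In all cases, \eqref{step} gives
\[
e_0+\mu\le e(n)<p .
\]

By genericity, $x=(x_1,\dots,x_n)$ is quasi-finite at $\xi$, with local degree $e_0$. Likewise $x'=(x_1,\dots,x_{n-1})$ has local degree $\mu$ on $\Gamma$ at $\xi$. A prime divisor of $Y$ through $\xi$ which is not in $\Gamma$ is a divisor of $X^\circ$ along which $f_0$ and $\theta$ do not vanish. So, near $\xi$ and outside $\Gamma$, the functions $g,f_0,\theta,s_i$ are units, and $x$ is \'etale by purity. On the other hand, $x$ is not \'etale at the points of $D'$.

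Let $\Delta_\xi\in k\{x'\}[x_n]$ be the characteristic polynomial of $x_n$ on the henselization of the cycle $\Gamma$ at $\xi$. It is monic of degree $\mu$, and
\[
\Delta_\xi(P)=\prod_{P'}\big(x_n(P)-x_n(P')\big).
\]
Here $P'$ runs, with multiplicities, over the $\mu$ points of $\Gamma(\cK)$ which specialize to $\xi$ under $v^+$ and satisfy $x'(P')=x'(P)$.

\emph{Step 4: the value of $\Delta_\xi$.} We show that each factor of this product has value at most $C\Lambda$. Let $(t_j)$ be a basis of $U'/f_0$. First we claim that
\begin{equation}\label{far}
\min_j v\big(t_j(P')-t_j(P)\big)\le C\Lambda .
\end{equation}
The affine coordinates of $X$ are quotients of linear combinations of the $t_j$ by $w/f_0$, and $v(w/f_0)\le3\Lambda$. If \eqref{far} failed for a large $C$, the affine coordinates of $P'$ would be so close to those of $P$ that $w,g,f_0,\theta$ would not vanish at $P'$. This is impossible for a point of $\Gamma$.

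Now keep $x'$ fixed and take $x_n=\sum\lambda_jt_j$, with indeterminates $\lambda_j$. Extend $v^+$ to $\cK(\lambda_j)$ by the Gauss valuation, and then to an algebraic closure. The preceding arguments remain valid in this setting. The value group is divisible, so the inertia group is a pro-$p$ group. It permutes the points $P'$, whose total multiplicity is less than $p$. Hence the $P'$ are defined over the maximal unramified extension. On that field the derivations $\partial_j=\partial/\partial\lambda_j$ do not lower values. We have
\[
\partial_j\big(x_n(P')-x_n(P)\big)=t_j(P')-t_j(P)+dx_n(\partial_jP'),
\]
where $\partial_jP'$ is a tangent vector at $P'$ to the fiber of $x'$.

The last term vanishes. This is clear if $P'$ is $\cK$-rational. Otherwise $P'$ is a generic point of a curve defined over $\cK$ and contained in the fiber. This curve is not contained in $\Gamma$, because $x'$ is quasi-finite on $\Gamma$ at $\xi$. So $P'\notin D$, and $x'$ is smooth at $P'$. Thus $P'\in D'$, and $dx_n$ vanishes on the tangent line to the fiber at $P'$.

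It follows that $v^+(x_n(P')-x_n(P))\le v^+(t_j(P')-t_j(P))$ for all $j$. Fix a non-zero $\pi\in\cK$ whose value slightly exceeds the bound in \eqref{far}. We have shown that $v^+(x_n(P')-x_n(P))\le v^+(\pi)$ for all $P'$. By quantifier elimination for algebraically closed valued fields, this condition on $(\lambda_j)$ is decided by the values of finitely many polynomials over $\cK$. These polynomials take their Gauss values at general $\lambda_j\in k$. So the condition holds for general $x_n$, and $v(\Delta_\xi)\le C\Lambda$.

\emph{Step 5: passage to the center of $v$.} The center of $P$ with respect to $v$ is a generization of $\xi$, so $R_1$ is finite over $A_0$. Let $A$ be the largest subring of $R_1$ which is finite \'etale over $A_0$. Let $\Delta\in A$ be an equation of the direct image of the divisor $\Gamma$ from $R_1$.

If $A^{sh}$ is the strict henselization of $A$, then $R_1\otimes_AA^{sh}$ is local. It is a direct factor of $\cO_{Y,\xi}^h\otimes_{k\{x\}}A^{sh}$. Hence $R_1$ has degree at most $e_0$ over $A$, and $\Delta$ divides $\Delta_\xi$ in $A^{sh}$. All the assertions follow.
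\end{proof}

\subsection{Functions of small order}

\begin{lem}\label{zariski}
Assume Theorem \ref{effective} in dimension $n-1$. Let $T$ be a germ of dimension $n$, let $u\in T$ be a monomial, and let $\Delta\in T$ satisfy $v(u\Delta)\le\Lambda$. Suppose that $\Delta$ has order $\mu\le e(n)$ in the quotient of $T$ by the variables of $u$.

Then there is a homomorphism of germs $T\to T'$ with some loss $b$, such that $u\Delta b$ is a monomial in $T'$, and both $b$ and the Jacobian have value at most $C\Lambda$.
\end{lem}

\begin{proof}
We use induction on $\mu$, the case $\mu=0$ being trivial. Complete the variables of $u$ to a regular system of parameters in a general way. We obtain $T=T_0\{z\}$, where $T_0$ is a germ of dimension $n-1$ containing the variables of $u$. Up to a unit,
\[
\Delta=z^\mu+a_1z^{\mu-1}+\dots+a_\mu,\qquad a_i\in\m_{T_0}.
\]
Since $\mu<p$, we may translate $z$ so that $a_1=0$. Put $a_0=1$.

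Suppose that $v(z)>\Lambda$. Then $v(a_\mu)\le\Lambda$. Apply Theorem \ref{effective} to $T_0$ and $ua_\mu$, and then substitute $z=a_\mu z_1$. The substitution has loss $a_\mu$ and Jacobian $a_\mu$, and $\Delta$ becomes $a_\mu$ times a unit. This settles the case.

Suppose that $v(z)\le\Lambda$. If $\m_{T_0}=0$ there is nothing to prove. Otherwise, by the choice of parameters, $\m_{T_0}$ contains an element of value at most $\Lambda$. A suitable power $c$ of this element satisfies $\mu\Lambda<v(c)\le(\mu+1)\Lambda$. Put $a_i'=a_i$ if $v(a_i)\le v(c)$, and $a_i'=a_i+c$ otherwise. Apply Theorem \ref{effective} to $T_0$ and $uc\prod a_i'$, obtaining $T_0\to T_0'$ with loss $b_0$. The homomorphism $T\to T_1=T_0'\{z\}$ has the same loss and the same Jacobian.

In $T_1$, the element $\Delta$ is a sum of monomials of the forms $a_i'z^{\mu-i}$ and $-cz^{\mu-i}$. Those which come from an index with $a_i'\ne a_i$ have value greater than $v(z^\mu)$. So the terms of least value are of the form $a_iz^{\mu-i}$, with $i$ in a non-empty set $I\subset\{0,2,3,\dots,\mu\}$.

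Let $u_1$ be the product of the variables of $zucb_0\prod a_i'$. Apply Lemma \ref{toric} to $R'=T_1$, $u_1$ and the terms of $\Delta$. We get a germ $T_2$ in which $\Delta=M\Delta_2$, where $M=a_{i_0}z^{\mu-i_0}$ for some $i_0\in I$. Let $\overline T$ be the quotient of $T_2$ by the variables of $u_1$. In $\overline T$ we have
\[
\Delta_2=\sum_{i\in I}\varepsilon_i,\qquad\varepsilon_i=a_iz^{\mu-i}/M,
\]
and the $\varepsilon_i$ are units.

The derivation $\partial=z\,\partial/\partial z$ acts on $\overline T$, and $\partial\varepsilon_i=(i_0-i)\varepsilon_i$. These eigenvalues are distinct in $k$. By Vandermonde's determinant, $\partial^j\Delta_2$ is a unit for some $j<|I|\le\mu$. So $\Delta_2$ has order less than $\mu$ in $\overline T$.

All the losses and Jacobians so far have value at most $C\Lambda$, and the losses are monomials in the variables of $u_1$. We conclude by applying the induction hypothesis to $T_2$, $u_1$ and $\Delta_2$.
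\end{proof}

\subsection{Proof of Theorem \ref{effective}}

We use induction on $n$. For $n=0$ the element $g$ is a unit. For $n>0$, apply Proposition \ref{projection}, and then Lemma \ref{zariski} to $A$, $u=1$ and $\Delta$. We get $A\to T$ with loss $b_T$, such that $\Delta b_T$ is a monomial. Let $u$ be the product of its variables. Then $v(u)\le C\Lambda$.

Let $R_2$ be the normalization of the component of $R_1\otimes_AT$ through the given point. It is finite of degree less than $p$ over $T$, and \'etale over $T[1/u]$. Apply Lemma \ref{toric} with $\Phi=\{1,s_1,\dots,s_l\}$, and call the resulting germ $S'$. The $s_i$ lie in $S'$, which is henselian, so we obtain $R\to S'$. The elements $g,f_0,\theta$ of $S'$ are invertible outside $u=0$, and hence are monomials. We have
\[
dy_1\wedge\dots\wedge dy_n=\delta\,\theta^{-1}f_0^{n+1}\,dx_1\wedge\dots\wedge dx_n .
\]
The Jacobians of $A\to T$ and $T\to S'$ have value at most $C\Lambda$. This gives the required bound on $\det(\partial y/\partial s')$.

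It remains to show that $R\to S'$ has loss $b=f_0\theta^2b_Tu$. Consider the subrings $A_0[s]\subset\Frac R_1$ and $T[s]\subset\Frac R_2$ generated by the $s_i$. They have these fields as fields of fractions. In both rings the equations $F_i=0$ and $f_i-x_if_0=0$ hold, and their Jacobian determinant is $\pm\theta/f_0$. By the Jacobian theorem,
\[
\theta R_1\subset A_0[s],\qquad\theta R_2\subset T[s].
\]

Now take a test for which $\beta(\m_{S'})$ is nilpotent, $d\in b\,\m_Q$, and $R$ is rational modulo $d$. By Lemma \ref{rules}, the $x_i$ are rational modulo $d/f_0$, and hence so is $A_0$. Then $R_1$, and with it $A$, is rational modulo $d/(f_0\theta)$. Next, $T$ is rational modulo $d/(f_0\theta b_T)$, and $R_2$ is rational modulo $d/(f_0\theta^2b_T)$. Finally $S'$ is rational modulo $d/b$. \qed

\section{The passage from characteristic $p$ to mixed characteristic}\label{mixed}

In this section $K$ is a function field, either of transcendence degree $n-1$ over $\Frac W$ or of transcendence degree $n$ over $k$. The second case, in which $p=0$ in $K$, is needed for the reduction to rank one.

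Let $O$ be a rank one valuation ring of $K$, with valuation $v$, such that $W\to O$ is local. A \textbf{model} of a subfield $L\subset K$ is a local ring which is essentially of finite type over $W$, is dominated by $O$, and has field of fractions $L$. We fix a sufficiently large integer $C_0$, depending only on $n$. Its size is specified in the proof of Proposition \ref{transfer}.

Let $[K:L]<\infty$, let $B$ be a regular model of $L$, and suppose that $p\in\pi^{C_0}B$ for some non-zero $\pi\in\m_B$. Choose $n$ elements of $B$, consisting of a regular system of parameters and lifts of a separating transcendence basis of the residue field over $k$. Since $p\in\m_B^2$, they define an unramified map to $\mathbb A^n_W$. We may therefore write
\[
B^h=\widetilde S/(p-h),\qquad h\in\pi^{C_0}\widetilde S .
\]
Here $\widetilde S$ is a henselized local ring of a smooth $W$-scheme of relative dimension $n$. We use the same letters for elements of $B^h$ and for chosen lifts to $\widetilde S$. In characteristic $p$ we take $h=0$.

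\begin{prop}\label{transfer}
In this situation, let $z_1,\dots,z_c\in\m_O$. Let $F_1,\dots,F_c\in\widetilde S[Z]$ vanish at $z$, with $F_i\equiv Z_i^{n_i}$ modulo the maximal ideal of $\widetilde S$. Put $\widetilde R=\widetilde S\{Z\}/(F)$ and $\Lambda=v(\pi)$. Assume the following.
\begin{enumerate}
\item The field $(\Frac B^h)(z)$ contains $K$.
\item We have $v(\sum a_\alpha z^\alpha)\le\min v(a_\alpha)+\Lambda$ for all $a_\alpha\in B^h$, the sum being over $\alpha_i<n_i$.
\item For some $c\times c$ minor $\delta$ of the Jacobian matrix of $F$, the norm of $\delta$ from $\widetilde R$ to $\widetilde S$ has value at most $\Lambda$.
\end{enumerate}
Let $a,a'\in B$ with $v(a)\le\Lambda$. Then $K$ has a regular model which contains $B$ and in which the ideal $(a,a')$ is principal.
\end{prop}

\begin{proof}
By (2), $\widetilde R/(p-h)$ is the domain $B^h[z]$. Replacing $a'$ by $a'+a$ if necessary, we may assume that $v(a')\le\Lambda$.

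\emph{Step 1: a presentation in characteristic $p$.} Let $\mathbf C$ be the completed algebraic closure of $K$, and let $\tau\colon\widetilde R\to O_{\mathbf C}$ be the natural map. In characteristic $p$, put $\cO=O_{\mathbf C}$. Otherwise let $\cO$ be the valuation ring of the tilt of $\mathbf C$. Its field of fractions is algebraically closed, and there is an isomorphism $\cO/(t)\cong O_{\mathbf C}/(p)$ of $k$-algebras which preserves values \cite[\S3]{Sc}.

Put $S=\widetilde S/(p)$ and $R=\widetilde R/(p)$. Lift the reduction of $\tau$ to a map $S\{Z\}\to\cO$, and correct it by Newton's lemma. We get a point of $R$ which agrees with $\tau$ modulo elements of value at least $v(p)-\Lambda$.

Let $g\in S$ be the product of $\pi aa'$ and the norm of $\delta$. By (2) and (3), Theorem \ref{effective} applies with $4\Lambda$ in place of $\Lambda$. It gives $R\to S'$ with loss $b$, such that $gb$ is a monomial.

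We modify $S'$ once more. Complete the variables of $gb$ to a regular system of parameters. For each new parameter $s$ with $v(s)>\Lambda$, substitute $s=\pi s_1$. Let $u$ be the product of the variables of $gb$ and the new parameters of value at most $\Lambda$. Apply Lemma \ref{toric} to $u$. With a suitable set $\Phi$, we obtain $\psi\colon R\to S'\to S''$ and an integer $C_1\ge1$, depending only on $n$, such that:
\begin{itemize}
\item $\pi$ is a monomial in $S''$, and $gb\pi u$ divides $\pi^{C_1}$;
\item one of $a,a'$ divides the other in $S''$;
\item $\pi S''$ contains a power of $\m_{S'}$;
\item $v(\det(\partial y/\partial s''))\le C_1\Lambda$, for coordinates $s''$ on $S''$.
\end{itemize}
We take $C_0=20C_1$.

\emph{Step 2: lifting $S''$.} Choose a henselian essentially smooth lift $\widetilde S''$ of $S''$ over $W$, and a lift $\widetilde\psi\colon\widetilde S\{Z\}\to\widetilde S''$ of $\psi$. Lift the monomial $\psi(\pi)$ to a monomial $\varpi$ in lifted parameters, and put
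\[
\Pi=\widetilde S''\{\zeta\}/(p-\varpi^{4C_1}\zeta).
\]
This is a henselian regular local ring, and $\Pi/(\zeta)=S''$.

In $\Pi$, the element $\widetilde\psi(\pi)$ is a unit multiple of $\varpi$, the minor $\widetilde\psi(\delta)$ divides $\varpi^{C_1}$, and $\widetilde\psi(F_i)\in(\varpi^{4C_1}\zeta)$. Newton's lemma gives $\psi_1\colon\widetilde R\to\Pi$, congruent to $\widetilde\psi$ modulo $\varpi^{3C_1}\zeta$. Then $\psi_1(h)\in(\varpi^{C_0})$. Put
\[
B''=\Pi/\big(\zeta-\psi_1(h)/\varpi^{4C_1}\big),\qquad d=\varpi^{3C_1}.
\]
The ring $B''$ is regular, with the same Krull dimension and residue field as $S''$, and $B''/(d)=S''/(\pi^{3C_1})$. In $B''$ we have $p=\psi_1(h)$, so $\psi_1$ induces a map $B^h[z]\to B''$. Since $a$ and $a'$ are monomials dividing $\pi^{C_1}$ in $S''$, one of them divides the other in $B''$.

\emph{Step 3: lifting the point.} We claim that $\tau$ extends to a local homomorphism $\tau''\colon B''\to O_{\mathbf C}$. In characteristic $p$ we have $B''=S''$, and there is nothing to prove.

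Otherwise, lift the point of $S''$, taken modulo $t$, to a map $\widetilde S''\to O_{\mathbf C}$. Extend it to $\Pi$ by sending $\zeta$ to $p/\varpi^{4C_1}$, which has value at least $16C_1\Lambda$. The composite with $\psi_1$ agrees with $\tau$ up to value $19C_1\Lambda$. Consider the $n+1$ equations
\[
p-\varpi^{4C_1}\zeta=0,\qquad\psi_1(y_i)=\tau(y_i)\quad(1\le i\le n)
\]
in the unknowns $(s'',\zeta)$, where the $\psi_1(y_i)$ are lifted to $\widetilde\psi(y_i)+\varpi^{3C_1}\zeta\,\widetilde S''\{\zeta\}$. Modulo $\zeta$, their Jacobian determinant is $\pm\varpi^{4C_1}\det(\partial\widetilde\psi(y)/\partial s'')$. Its value is thus at most $5C_1\Lambda$.

Newton's lemma gives a solution $\tau''$ within value $14C_1\Lambda$ of the approximate one. The maps $\tau''\psi_1$ and $\tau$ are solutions of $F=0$ with the same coordinates $y$, and they are congruent modulo $\delta\m$. Hence they are equal. It follows that $\tau''$ kills $p-\psi_1(h)$, and so it factors through $B''$. This proves the claim.

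In particular $B^h[z]\to B''$ is injective. By (1), we get $K\subset\Frac B''$.

\emph{Step 4: a birational model.} Consider the test given by $Q=B''$, $K_0=K$, $d$, and the natural map $\beta\colon S''\to B''/(d)$. The ideal $\beta(\m_{S'})$ is nilpotent. Hence so is the image of $\m_B$, and the images of $B^h$ and $B$ in $B''/(d)$ coincide. As the $z_i$ lie in $K$, the ring $R$ is rational modulo $d$.

So $S'$ is rational modulo $d/b$. By Lemma \ref{rules}(1) and (2), the quotients $s/\pi$ and the Laurent monomials used to construct $S''$ are rational modulo $d/(b\pi u)$. This element lies in $\m_{B''}^2$. Therefore $B''\cap K$ maps onto $B''/\m_{B''}^2$.

Adjoin to $B$ finitely many elements of $B''\cap K$ which generate the residue field and the maximal ideal of $B''$. Normalize in $K$, and let $B'$ be the localization at the center of $B''$. Then $B'\subset B''$, and the map of completions $\widehat{B'}\to\widehat{B''}$ is surjective.

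The two rings have the same residue field. By the dimension formula, they have the same Krull dimension. Since $B'$ is normal and excellent, $\widehat{B'}$ is a domain, so the map is an isomorphism. Hence $B'$ is regular, and $(a,a')B'$ is principal. Finally, $\tau''$ restricts to the inclusion of $B'$ in $K$, so $O$ dominates $B'$.
\end{proof}

\begin{cor}\label{exhaust}
Let $B$ be a regular model of $K$ with $p\in\pi^{C_0}B$ for some non-zero $\pi\in\m_B$. Then every finite subset of $O$ is contained in a regular model of $K$ containing $B$.
\end{cor}

\begin{proof}
We use Proposition \ref{transfer} with $L=K$ and $c=0$, in which case (1)--(3) hold trivially. It suffices to treat one element $a'/a\in O$, with $a,a'\in B$.

If $v(a)\le v(\pi)$, make $(a,a')$ principal. Otherwise make $(\pi,a)$ and $(\pi,a')$ principal, and replace $a,a'$ by $a/\pi,a'/\pi$. Since $v$ has rank one, this process stops.
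\end{proof}

\begin{lem}\label{ultra}
Suppose that $K$ has characteristic $p$, or that $v$ is not discrete. Then $K$ has a regular model $B$ with $p\in\pi^{C_0}B$ for some non-zero $\pi\in\m_B$.
\end{lem}

\begin{proof}
We construct a subfield $L$ and data satisfying the hypotheses of Proposition \ref{transfer}. The Lemma then follows by taking $a=a'=1$.

In characteristic $p$, let $L$ be generated by a separating transcendence basis contained in $O$. In characteristic zero, choose $\pi\in K$ transcendental over $\Frac W$ with $0<v(\pi)<v(p)/C_0$. Extend it to a transcendence basis $\pi,t_2,\dots,t_{n-1}$ contained in $O$, and let $L$ be the field it generates. The ring $W[\pi,t_2,\dots,t_{n-1},p/\pi^{C_0}]$ is regular at the center of $v$.

In both cases Corollary \ref{exhaust} applies to $L$. So every finite subset of the valuation ring of the henselization $L^h$ lies in $B^h$, for some regular model $B$ of $L$ containing the initial one. If $K^h=L^h(z)$, condition (1) of Proposition \ref{transfer} holds as soon as $B$ is large enough.

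\emph{Characteristic $p$.} Choose a primitive element $z\in\m_O$ of $K/L$. Let $F$ be its minimal polynomial over $L^h$, and let $\delta=\partial F/\partial Z$. Take $B$ large enough for the coefficients of $F$ to lie in $B^h$. The dual basis for the trace form shows that (2) holds for some finite $\Lambda$, and the norm of $\delta$ is non-zero. It suffices to take $\pi\in\m_B$ of large value.

\emph{Characteristic zero.} Here $\pi$ is already fixed, and we must choose $z$ well. Let $L^*\subset K^*$ be ultrapowers of $L^h\subset K^h$, for a non-principal ultrafilter on $\mathbb N$. Let $v'$ be the coarsening of their valuation by the convex subgroup of infinitesimal values. Its residue fields $\kappa_L\subset\kappa_K$ have characteristic $p$.

Since the value group of $L$ is dense in $\mathbb R$, that of $(L^*,v')$ is divisible. Moreover $v'$ is composed of a valuation of residue characteristic zero and a real valuation, and the latter is spherically complete by saturation. So $(L^*,v')$ is henselian and defectless, and
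\[
[\kappa_K:\kappa_L]=[K^h:L^h].
\]

Choose $z_1,\dots,z_c$ in the ultrapower of $K$ whose residues $\overline z_i$ generate $\kappa_K$ over $\kappa_L$. This is possible because $K$ is dense in $K^h$. Let $n_i$ be the degree of $\overline z_i$ over $\kappa_L(\overline z_1,\dots,\overline z_{i-1})$. The $z^\alpha$ with $\alpha_i<n_i$ form a basis of the valuation ring of $(K^*,v')$ over that of $(L^*,v')$. Expressing $z_i^{n_i}$ in this basis gives relations
\[
F_i=Z_i^{n_i}-\sum a_{i\alpha}Z^\alpha ,
\]
whose reductions $\overline F_i$ are the successive minimal polynomials of the $\overline z_i$.

Multiply $z_1,z_2,\dots$ in turn by suitable elements of $L^*$ of infinitesimal value. We may then assume that all the $z_i$ and $a_{i\alpha}$ have positive value for the uncoarsened valuation. The residues of the $z^\alpha$ are linearly independent, so the inequality in (2) holds for all $a_\alpha\in L^*$.

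For almost every index of the ultrapower, choose $B$ so that $B^h$ contains the components of the $a_{i\alpha}$ and (1) holds. Write $B^h=\widetilde S/(p-h)$, and let $t_1',\dots,t_n'$ be coordinates on $\widetilde S$. The ultraproduct of the rings $\widetilde S$ maps to $\kappa_L$, and this map kills $p$. Now $\widetilde S/(p)$ is spanned over its $p$-th powers by the monomials in the $t'_j$ with exponents less than $p$. So every element $a$ of the ultraproduct satisfies
\[
d\overline a=\sum_j\overline{\partial a/\partial t_j'}\;d\overline{t_j'}\qquad\text{in }\Omega_{\kappa_L/\mathbb F_p}.
\]

The field $\kappa_K$ is separable over $\mathbb F_p$. Hence the $d\overline F_i$ are linearly independent in $\Omega_{\kappa_L[Z]/\mathbb F_p}\otimes\kappa_K$. By the displayed formula, some minor $\delta$ of the Jacobian matrix of $F$ with respect to $(t',Z)$ has non-zero image in $\kappa_K$. Its norm has non-zero image in $\kappa_L$, and thus has infinitesimal value. By \L o\'s's theorem, (1), (2) and (3) hold for almost every index.
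\end{proof}

\begin{lem}\label{discrete}
Suppose that $K$ has characteristic zero and that $v$ is discrete. Then every finite subset of $O$ is contained in a regular model of $K$.
\end{lem}

\begin{proof}
This is a variant of N\'eron's argument. For $n=1$, the ring $O$ is itself a model. For $n\ge2$, choose generators $t_1,\dots,t_n\in O$ of $K$ over $\Frac W$ such that $t_1=\pi$ is a uniformizer. Let $A_0$ be the localization of $W[T_1,\dots,T_n]$ at the center of the map $T_j\mapsto t_j$, and let $f$ generate the kernel of $A_0\to O$.

Let $A_{i+1}$ be the localization of $A_i[\m_{A_i}/T_1]$ at the center of the induced map to $O$. These rings are regular. Let $f_i=f/T_1^{e_i}$ be the strict transform of $f$ in $A_i$.

In $\Omega_{A_0/W}\otimes K$, let $M_i$ be the $O$-module generated by $dA_i$ and $dT_1/T_1$. Then $M_{i+1}\subset\pi^{-1}M_i$, and $df/\pi^{e_i}=df_i\in M_i$. If every $f_i$ had order at least two, we would have $e_i\ge2i$, and so $df\in\pi^iM_0$ for all $i$. This is impossible, because $df\ne0$ and $M_0$ is finitely generated.

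So some $f_i$ has order one, and $B=A_i/(f_i)$ is a regular model of $K$ containing $\pi$. Its successive quadratic transforms along $v$ are regular. In a sufficiently high one, any given non-zero element of $B$ is a power of $\pi$ times a unit. Their union is therefore $O$.
\end{proof}

\begin{thm}\label{main}
Let $V$ be a complete discrete valuation ring of characteristic zero, with algebraically closed residue field of characteristic $p$. Let $X$ be an integral flat $V$-scheme of finite type whose generic fiber has dimension $n-1$, and assume that $p>6\cdot4^nn!$. Let $\nu$ be a valuation of the function field of $X$, centered at $x\in X$.

Then there is a regular local ring which is dominated by $\nu$, contains $\cO_{X,x}$, is essentially of finite type over it, and has the same field of fractions.
\end{thm}

\begin{proof}
Let $k$ be the residue field of $V$. Then $V$ is finite over $W=W(k)$. Consider the local domains essentially of finite type over $W$ whose field of fractions has transcendence degree at most $n-1$ over $\Frac W$, or at most $n$ over $k$. This class is stable under localization, passage to a quotient domain, and local blowing up.

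J. Novacoski and M. Spivakovsky \cite[Theorem 1.1]{NS} proved that, in such a class, Local Uniformization for all rank one valuations implies Local Uniformization for all valuations. So let $\nu$ have rank one and be centered on a ring $R$ of the class. If its residue characteristic is zero, the result is Zariski's theorem \cite{Za}.

Otherwise we are in the setting of this section, possibly with a smaller $n$, and $R$ is a model. It is a localization of a $W$-algebra generated by finitely many elements of the valuation ring. These elements lie in a regular model, by Lemma \ref{discrete} in the discrete case of mixed characteristic, and by Lemma \ref{ultra} and Corollary \ref{exhaust} in the remaining cases. That model contains $R$.
\end{proof}

\end{document}
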